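\documentclass[a4paper, 11pt]{amsproc}

\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gad}{\overline{G}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
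\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Congruence is a Spectral Invariant of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vign\'{e}ras constructed isospectral hyperbolic manifolds from congruence subgroups. Later, Reid and Prasad--Rapinchuk showed that the Laplace spectrum of an arithmetic manifold often determines its commensurability class. A single class, however, can contain both congruence and noncongruence manifolds.

In this article, we prove that a closed orientable hyperbolic manifold isospectral to a congruence one is itself congruence. The result holds in every dimension, and for all rank one symmetric spaces of noncompact type. More precisely, we recover the volume of the congruence closure from Gauss sums over closed geodesics.
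\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s1}

The \emph{principal congruence subgroups}
\[
	\Gamma(N) := \ker \bigl( \SL_2(\Z) \to \SL_2(\Z/N\Z) \bigr)
\]
and the groups containing them form a very small part of the subgroups of finite index in $\SL_2(\Z)$. The same distinction makes sense for any arithmetic lattice $\Gamma$. There is a smallest congruence lattice $\Gamma^c$ containing $\Gamma$, its \emph{congruence closure}, and $\Gamma$ is congruence exactly when $[\Gamma^c : \Gamma] = 1$. Noncongruence subgroups exist in every arithmetic Fuchsian group, in every arithmetic Kleinian group (Lubotzky~\cite{Lub83}), and in hyperbolic lattices of every dimension (Millson~\cite{Mil76}). Much of the finer spectral theory of arithmetic manifolds, such as Selberg's eigenvalue bound, is special to the congruence case. One may therefore ask whether the spectrum detects this case.

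Let us recall what is known. In 1980, Vign\'{e}ras~\cite{Vig80} used orders in quaternion algebras to construct congruence hyperbolic $2$- and $3$-manifolds which are isospectral but not isometric. Sunada~\cite{Sun85} then found a general construction by finite coverings. In the opposite direction, Reid~\cite{Rei92} and Chinburg--Hamilton--Long--Reid~\cite{CHLR08} proved that isospectral arithmetic hyperbolic manifolds of dimension $2$ or $3$ are commensurable. Prasad--Rapinchuk~\cite{PR09} treated the locally symmetric spaces of absolutely simple real groups. They showed that arithmeticity is a spectral invariant in rank one, and that the commensurability class is one for many types of groups. These theorems depend only on the set of lengths of closed geodesics up to rational multiples. Since that set does not change in finite coverings, it cannot distinguish $\Gamma$ from $\Gamma^c$.

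The work closest to ours is the recent article of Katz--McReynolds~\cite{KM26}. They obtained spectral rigidity and a converse to the construction of Vign\'{e}ras for certain \emph{principal} congruence quotients, starting from the fact that isospectral Fuchsian groups have the same traces. For arbitrary congruence groups, the following question seems to have been open even for surfaces.
\begin{quote}
	Can a congruence manifold be isospectral to a noncongruence one?
\end{quote}

We show that the answer is no. Let $X$ be a real, complex, quaternionic, or octonionic hyperbolic space, and $\calG$ the identity component of its isometry group. For $X = \bbH^n$, the quotients below are exactly the closed orientable hyperbolic $n$-manifolds. The word \emph{isospectral} always refers to the Laplacian on functions.

\begin{thm}[Theorem~\ref{main}]\label{intro-main}
	Let $\Gamma_1, \Gamma_2 \subset \calG$ be torsion-free cocompact lattices such that $\Gamma_1 \backslash X$ and $\Gamma_2 \backslash X$ are isospectral. If $\Gamma_1$ is arithmetic, then so is $\Gamma_2$, and
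	\[
		[\Gamma_1^c : \Gamma_1] = [\Gamma_2^c : \Gamma_2].
	\]
	In particular, if $\Gamma_1$ is congruence, then so is $\Gamma_2$.
\end{thm}

There is no condition on the level or the field of definition. We do not assume that the lattices are commensurable, and we use no information on the congruence kernel. For $X \neq \bbH^3$, the assertion on arithmeticity is due to Prasad--Rapinchuk.

The proof has two parts. The first is a formula for the volume of the congruence closure. For a class function $\varphi$ on $\Gamma$, we write $\langle \varphi \rangle_\Gamma$ for its mean value over the closed geodesics ordered by length.

\begin{thm}[Corollary~\ref{volume-formula}]\label{intro-volume}
	Let $\Gamma \subset \calG$ be a torsion-free cocompact arithmetic lattice, and $d$ the dimension of the $\Q$-group defining it. For the class functions $\varphi_{N,a,b}$ of Definition~\ref{def-phi}, we have
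	\[
		\lim_{N} \lim_{a \to \infty} \lim_{b \to \infty} N^{bd/2} \, \lvert \langle \varphi_{N,a,b} \rangle_\Gamma \rvert = c(X,d) \vol(\Gamma^c \backslash X).
	\]
	Here $N$ runs over $2, 2 \cdot 3, 2 \cdot 3 \cdot 5, \dots$, and $c(X,d) > 0$ depends only on $X$ and $d$.
\end{thm}

For instance, let $\Gamma$ be derived from a quaternion algebra over $\Q$. A closed geodesic $\gamma$ of length $\ell$ has integral trace $t = 2\cosh(\ell/2)$, and for $N^a > 4$ we have
\[
	\varphi_{N,a,b}(\gamma) = \begin{cases}
		\exp\bigl(2\pi i (t^2-4)/N^b\bigr) &\text{if } t \equiv \pm 2 \pmod{N^a},\\
		0 &\text{otherwise}.
	\end{cases}
\]
The mean value is a Gauss sum over the closure of $\Gamma$ in an $N$-adic group. Only a small neighborhood of the identity contributes to it, so that the sum measures the volume of the closure. This is an elementary form of the principle, going back to Harish-Chandra, that the orbital integrals of a function determine its value at the identity.

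In this example, $\varphi_{N,a,b}$ is visibly a function of the length. In higher dimensions a closed geodesic also has a holonomy, and the element $\gamma$ need not lift to the rational points of the simply connected group. The second part of the proof deals with both difficulties.

\begin{thm}[Lemma~\ref{density} and Theorem~\ref{tori}]\label{intro-tori}
	Let $\Gamma_1, \Gamma_2 \subset \calG$ be torsion-free cocompact arithmetic lattices with the same set of lengths. After removing a set of conjugacy classes of density zero from each, the following holds. If $\gamma_1 \in \Gamma_1$ and $\gamma_2 \in \Gamma_2$ have the same length, then the corresponding maximal tori of the simply connected groups admit a $\Q$-isomorphism which respects the roots and matches the lifts of $\gamma_1$ with those of $\gamma_2$.
\end{thm}

Here we use the generic elements introduced by Prasad--Rapinchuk. Theorem~\ref{intro-tori} refines their isogeny theorem~\cite[Section 4]{PR09} when the lengths are equal. The refinement is needed because a Gauss sum changes when an element is replaced by a power.

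This article is arranged as follows. Section~\ref{s2} collects the known facts on closed geodesics and rational structures that we use. In Section~\ref{s3}, we study generic elements and prove Theorem~\ref{intro-tori}. In Section~\ref{s4}, we evaluate the Gauss sums and deduce Theorems~\ref{intro-volume} and~\ref{intro-main}. Appendix~\ref{sA} reviews the $p$-adic method of stationary phase.


\section{Closed geodesics}\label{s2}

Throughout, $\Gamma \subset \calG$ is a torsion-free cocompact lattice, and $\kappa$ denotes the Killing form of the Lie algebra under consideration. Every $1 \neq \gamma \in \Gamma$ is semisimple and has the form
\[
	\gamma = m \exp(\ell(\gamma) H),
\]
where $\ell(\gamma) > 0$ is the length, $H \in \Lie \calG$ generates the translation of unit speed along the axis of $\gamma$, and $m$ fixes the axis pointwise. We scale the metric so that the smallest positive eigenvalue of $\ad H$ is $1$. The number $\kappa(H,H)$ depends only on $X$. The centralizer of $H$ in $\Lie \calG$ is the orthogonal sum of $\R H$ and the Lie algebra of a compact subgroup. Let $\frn$ be the sum of the eigenspaces of $\ad H$ with positive eigenvalues.

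\subsection{Mean values}

Let $\gamma_0$ be the primitive element of which $\gamma$ is a positive power. We put
\[
	w(\gamma) := \frac{\ell(\gamma_0)}{\det(1 - \Ad(\gamma)^{-1} \mid \frn)} > 0.
\]
For a bounded class function $\varphi$ on $\Gamma$, we define
\[
	\langle \varphi \rangle_\Gamma := \lim_{L \to \infty} \frac{\sum_{\ell(\gamma) \leq L} w(\gamma) \varphi(\gamma)}{\sum_{\ell(\gamma) \leq L} w(\gamma)}
\]
when the limit exists. The sums run over the nontrivial conjugacy classes. The \emph{density} of a set of conjugacy classes is the mean value of its characteristic function.

\begin{prop}[Selberg, Gangolli~\cite{Gan77}]\label{trace-formula}
	The spectrum of $\Gamma \backslash X$ determines its volume and the function $\ell \mapsto \sum_{\ell(\gamma) = \ell} w(\gamma)$.
\end{prop}

Indeed, Weyl's law gives the volume. In the trace formula, the remaining geometric terms are $w(\gamma) e^{-\rho \ell(\gamma)} g(\ell(\gamma))$, where $g$ is an arbitrary even test function and $2\rho = \tr(\ad H \mid \frn)$. In particular, the spectrum determines the set of lengths, as well as $\langle h \circ \ell \rangle_\Gamma$ for every bounded function $h$ for which this mean value exists.

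\begin{prop}[Parry--Pollicott~\cite{PP86}, Adachi--Sunada~\cite{AS87}]\label{Chebotarev}
	If a class function $\varphi$ factors through a finite quotient of $\Gamma$, then $\langle \varphi \rangle_\Gamma$ exists and equals the average of $\varphi$ over that quotient.
\end{prop}

This Chebotarev theorem is usually stated for primitive classes counted with weight $1$. Our form follows by partial summation, since $w(\gamma) = \ell(\gamma)(1+o(1))$ for primitive classes, and the other classes make up an exponentially small proportion.

\subsection{Rational structures}\label{s2-2}

Let $F$ be the field generated by $\tr \Ad(\gamma)$ for $\gamma \in \Gamma$. For $X = \bbH^3$, we regard $\calG = \PGL_2(\C)$ as a complex group and take complex traces. If $X \neq \bbH^2$, then $F$ is a number field by local rigidity~\cite[Chapters VI, VII]{Rag72}. If $X = \bbH^2$, the same is true as soon as all $e^{\ell(\gamma)}$ are algebraic, because $F$ is finitely generated. From now on we assume that $F$ is a number field.

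By Vinberg~\cite{Vin71}, the group $\Gamma$ lies in the $F$-points of an absolutely simple adjoint $F$-form of $\calG$. Let $\Gad$ be the restriction of scalars of this form to $\Q$. Then $\Gamma \subset \Gad(\Q)$, the group $\calG$ is the identity component of one simple factor of $\Gad(\R)$, and $\Gad(\Q)$ embeds in that factor.

The group $\Gamma$ is Zariski dense in $\Gad$. To see this, note that its closure projects onto every simple factor over $\Qbar$ by Borel's density theorem. No two of these projections differ by an isomorphism, since distinct embeddings of $F$ give distinct adjoint traces. Hence the claim follows from Goursat's lemma.

Let $\pi: G \to \Gad$ be the simply connected covering, $Z$ its kernel, $\frg$ the Lie algebra of $G$ over $\Q$, and $d := \dim \frg$. Over $\Qbar$, the simple factors of $G$ are permuted transitively by $\Gal(\Qbar/\Q)$, and their common type depends only on $X$. We put
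\[
	\widetilde{\Gamma} := \pi^{-1}(\Gamma) \subset G(\Qbar), \qquad \Lambda := \widetilde{\Gamma} \cap G(\Q).
\]
The finitely generated group $\Gamma/\pi(\Lambda)$ embeds in the abelian torsion group $H^1(\Q, Z)$, and is therefore finite. Thus $\Lambda$ is finitely generated and Zariski dense in $G$. By the strong approximation theorem of Weisfeiler~\cite{Wei84} and Nori~\cite{Nor87}, there is an integer $n \geq 1$ such that
\begin{equation}\label{SA}
	\Lambda \text{ is a dense subgroup of } \prod_{p \nmid n} G(\Z_p).
\end{equation}

The lattice $\Gamma$ is arithmetic if and only if it preserves a $\Z$-lattice in $\frg$ and the other simple factors of $\Gad(\R)$ are compact. An arithmetic lattice is \emph{congruence} if it contains $\pi(G(\Q) \cap K)$ for some compact open subgroup $K \subset G(\A_f)$. For Fuchsian and Kleinian groups, this is the usual definition by principal congruence subgroups of quaternion orders.


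\section{Generic elements}\label{s3}

\subsection{Definitions}

We regard $\Qbar$ as a subfield of $\C$. For a maximal $\Q$-torus $T \subset G$, let $P$ be its character group, $\Phi \subset P$ the set of roots, $W$ the Weyl group, and $V := P \otimes \Q$. Since $G$ is simply connected, $P$ is the weight lattice of $\Phi$. The Killing form induces an inner product on $V$ which is invariant under $\Gal(\Qbar/\Q)$.

Only finitely many subgroups of $P$ are generated by subsets of $\Phi + \Phi$. Let $k$ be a common multiple of the indices of those having finite index. We may take $k$ independent of $T$. We fix a finite Galois extension $E/\Q$ such that
\begin{enumerate}
	\item $G$ splits over $E$,
	\item $\widetilde{\Gamma} \subset G(E)$,
	\item $E$ contains the $k$-th roots of unity.
\end{enumerate}
The second condition can be met because $\widetilde{\Gamma}$ is finitely generated. When we compare two lattices, we use one field $E$ for both. By the first condition, $\Gal(\Qbar/E)$ acts on $P$ through a subgroup of $W$.

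\begin{defi}
	An element $\gamma \in \Gamma$ is \emph{generic} if it is regular in $\Gad$ and, for the maximal $\Q$-torus $T \subset G$ containing $\pi^{-1}(\gamma)$, the map $\Gal(\Qbar/E) \to W$ is surjective.
\end{defi}

The next lemma is proved by a standard sieve; compare Jouve--Kowalski--Zywina~\cite{JKZ13}.

\begin{lem}\label{density}
	The generic elements have density $1$. Moreover, they contain a coset of a subgroup of finite index in $\Gamma$.
\end{lem}

\begin{proof}
	Enlarging $n$ in \eqref{SA}, we may assume that our model of $G$ is a split semisimple group over $\mathcal{O}_E[1/n]$ whose group of points contains $\widetilde{\Gamma}$. A split maximal torus identifies the Weyl groups of all maximal tori with one group $W$, up to inner automorphisms. Let $S$ be a finite set of large primes which split completely in $E$, and choose a prime of $E$ above each. The reduction map
	\[
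		\widetilde{\Gamma} \to \prod_{p \in S} G(\F_p)
	\]
	is surjective by \eqref{SA}.

	Let $C$ be a conjugacy class of $W$. A regular semisimple element of $G(\F_p)$ has \emph{type} $C$ if Frobenius acts on the characters of its centralizer by an element of $C$. The maximal tori of type $C$ form one conjugacy class, and each has index $\lvert W \rvert/\lvert C \rvert$ in its normalizer in $G(\F_p)$~\cite[Section 3.3]{Car85}. Hence the proportion of elements of type $C$ is $\lvert C \rvert/\lvert W \rvert + O(1/p)$, which is at least $1/(2\lvert W \rvert)$ for large $p$.

	Suppose that $g \in \widetilde{\Gamma}$ has a reduction of type $C$. Then $g$ is regular, and its centralizer is a torus over $\Z_p$ on whose characters Frobenius acts by an element of $C$. Thus the image of $\Gal(\Qbar/E)$ in $W$ meets $C$. If this holds for every $C$, then $\pi(g)$ is generic, since no proper subgroup of a finite group meets all conjugacy classes.

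	The condition that all types occur among the primes of $S$ is invariant under conjugation and under multiplication by $Z$. It therefore defines a union of conjugacy classes in a finite quotient of $\Gamma$, of proportion at least
	\[
		1 - \lvert W \rvert \left(1 - \frac{1}{2 \lvert W \rvert}\right)^{\lvert S \rvert}.
	\]
	This tends to $1$ as $\lvert S \rvert \to \infty$. Both assertions follow, the first by Proposition~\ref{Chebotarev}.
\end{proof}

\subsection{Elements of equal length}

If $e^{2\ell}$ is algebraic, we denote by $U(\ell)$ the subspace of $\Qbar^{\times} \otimes \Q$ spanned by its Galois conjugates. For $1 \neq \gamma \in \Gamma$, choose a maximal $\Q$-torus $T \subset G$ containing $\pi^{-1}(\gamma)$. Evaluation at a lift of $\gamma$ gives a linear map
\[
	\mathrm{ev}_\gamma: V \to \Qbar^{\times} \otimes \Q.
\]
The roots span $V$ and are characters of $\pi(T)$, in which $\gamma$ is a rational point. Hence $\mathrm{ev}_\gamma$ is independent of the lift and commutes with $\Gal(\Qbar/\Q)$.

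\begin{lem}\label{evaluation}
	The image of $\mathrm{ev}_\gamma$ contains $U(\ell(\gamma))$. If $\gamma$ is generic, then the following hold.
	\begin{enumerate}
		\item The $\Gal(\Qbar/\Q)$-module $V$ is absolutely irreducible, and $\mathrm{ev}_\gamma: V \to U(\ell(\gamma))$ is an isomorphism.
		\item There is $\chi \in \Phi + \Phi$ such that $\chi(\gamma) = e^{2\ell(\gamma)}$ and $\lVert \chi \rVert^2 = 4/\kappa(H,H)$.
	\end{enumerate}
\end{lem}

\begin{proof}
	The operator $\Ad(\gamma)$ has an eigenvalue of absolute value $e^{\ell(\gamma)}$ on $\Lie \calG \otimes \C$. It equals $\beta(\gamma)$ for a root $\beta$ occurring in this ideal. Let $\overline{\beta}$ be the complex conjugate root, and put $\chi := \beta + \overline{\beta}$. Then $\chi(\gamma) = \lvert \beta(\gamma) \rvert^2 = e^{2\ell(\gamma)}$, which gives the first assertion.

	Let $\gamma$ be generic. The spans of the irreducible components of $\Phi$ are absolutely irreducible and pairwise non-isomorphic $W$-modules. The image of $\Gal(\Qbar/\Q)$ contains $W$ and permutes these spans transitively. Thus $V$ is absolutely irreducible. Since $e^{2\ell(\gamma)}$ is not a root of unity, we get (1).

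	As $\gamma$ is regular, $H$ lies in $\Lie T(\R)$, and $\beta(H) = 1$. On the orthogonal complement of $H$ in $\Lie T(\R)$, the root $\beta$ is purely imaginary. Indeed, it vanishes on the other simple factors, and the part of this complement in $\Lie \calG$ is compact. Hence $\chi = 2\kappa(H, \cdot)/\kappa(H,H)$ as a linear form, which proves (2).
\end{proof}

We now compare two lattices $\Gamma_1$ and $\Gamma_2$ as in Section~\ref{s2-2}. The objects attached to them carry the same subscripts.

\begin{thm}[Theorem~\ref{intro-tori}]\label{tori}
	Suppose that $\Gamma_1$ and $\Gamma_2$ have the same set of lengths. Then $G_1$ and $G_2$ are isomorphic over $\Qbar$. If $\gamma_1 \in \Gamma_1$ is generic and $\gamma_2 \in \Gamma_2$ has the same length, then $\gamma_2$ is generic, and there is a $\Q$-isomorphism $\iota: T_2 \to T_1$ of the corresponding tori such that
	\[
		\iota^*(\Phi_1) = \Phi_2, \qquad \iota(\pi_2^{-1}(\gamma_2)) = \pi_1^{-1}(\gamma_1).
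	\]
\end{thm}

\begin{proof}
	By Lemmas~\ref{density} and~\ref{evaluation}, the absolute rank of $G_i$ is the maximum of $\dim U(\ell)$ over all lengths. Thus $G_1$ and $G_2$ have the same rank. Their simple factors have the same type, so they are isomorphic over $\Qbar$.

	Put $\ell := \ell(\gamma_1) = \ell(\gamma_2)$. The image of $\mathrm{ev}_{\gamma_2}$ contains $U(\ell)$, and $\dim U(\ell) = \dim V_1 = \dim V_2$. Hence $\mathrm{ev}_{\gamma_2}$ is an isomorphism onto $U(\ell)$, and in particular $\gamma_2$ is regular. We obtain a Galois equivariant isomorphism
	\[
		\sigma := \mathrm{ev}_{\gamma_2}^{-1} \circ \mathrm{ev}_{\gamma_1}: V_1 \to V_2.
	\]
	The image of $\Gal(\Qbar/E)$ in $W_2$ is $\sigma W_1 \sigma^{-1}$. As $\lvert W_1 \rvert = \lvert W_2 \rvert$, it equals $W_2$, that is, $\gamma_2$ is generic.

	Next we show that $\sigma$ respects the roots. The characters of Lemma~\ref{evaluation} (2) satisfy $\sigma \chi_1 = \chi_2$ and $\lVert \chi_1 \rVert = \lVert \chi_2 \rVert$. An invariant inner product on an absolutely irreducible module is unique up to a scalar, so $\sigma$ is an isometry. For $\beta \in \Phi_1$, the reflection $\sigma s_\beta \sigma^{-1}$ belongs to $W_2$. Hence $\sigma \beta = c \beta'$ with $\beta' \in \Phi_2$ and $c \in \Q$. Then $c^2$ is a ratio of squared root lengths in a root system of one irreducible type, so $c^2 \in \{1, 2^{\pm 1}, 3^{\pm 1}\}$. This forces $c = \pm 1$. It follows that $\sigma \Phi_1 = \Phi_2$ and $\sigma P_1 = P_2$. Therefore $\sigma = \iota^*$ for a $\Q$-isomorphism $\iota: T_2 \to T_1$. Since the center is the common kernel of the roots, we have $\iota(Z_2) = Z_1$.

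	Finally, choose lifts $g_i \in T_i(E)$ of $\gamma_i$, and put $z := \iota(g_2) g_1^{-1} \in T_1(E)$. It remains to show that $z \in Z_1$. For every $\tau \in \Gal(\Qbar/\Q)$, we have
	\[
		(\tau \chi_1)(z) = \frac{(\tau \chi_2)(\gamma_2)}{(\tau \chi_1)(\gamma_1)} = \frac{\tau(e^{2\ell})}{\tau(e^{2\ell})} = 1.
	\]
	The characters $\tau \chi_1$ lie in $\Phi_1 + \Phi_1$ and span $V_1$. By the choice of $k$, we get $z^k = 1$, and hence $\lambda(z) \in E$ for all $\lambda \in P_1$. For $\tau \in \Gal(\Qbar/E)$, this gives $(\tau \lambda)(z) = \tau(\lambda(z)) = \lambda(z)$. Taking $\tau$ to act as $s_\beta$, we find that
	\[
		\beta(z)^{\langle \lambda, \beta^\vee \rangle} = 1 \qquad (\lambda \in P_1,\ \beta \in \Phi_1).
	\]
	For each root $\beta$, the weight lattice contains a $\lambda$ with $\langle \lambda, \beta^\vee \rangle = 1$. Thus all roots are trivial on $z$, as required.
\end{proof}

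For $X \neq \bbH^3$, the following corollary is a result of Prasad--Rapinchuk~\cite{PR09}. We include a proof which applies to all $X$.

\begin{cor}\label{arithmetic}
	If $\Gamma_1$ and $\Gamma_2$ have the same set of lengths and $\Gamma_1$ is arithmetic, then $\Gamma_2$ is arithmetic.
\end{cor}

\begin{proof}
	For every length $\ell$ of $\Gamma_2$, the number $e^\ell$ is algebraic, so Section~\ref{s2-2} applies to $\Gamma_2$. Write $\frg_2 \otimes \R = \Lie \calG \oplus \frg'$ as a sum of ideals. By Lemma~\ref{density}, there is a coset $\eta \Delta$ consisting of generic elements, with $\Delta$ of finite index in $\Gamma_2$. For $\gamma \in \eta \Delta$, Theorem~\ref{tori} shows that $\Ad(\gamma)$ has the same eigenvalues on $\frg_2$ as some nontrivial element of $\Gamma_1$ has on $\frg_1$. Hence its trace is an integer, and exactly $2 \dim \frn$ of its eigenvalues are off the unit circle. All of the latter occur on $\Lie \calG$, so that $\lvert \tr(\Ad(\gamma) \mid \frg') \rvert \leq d_2$.

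	Since $\Delta$ is Zariski dense, the span of $\Ad(\Delta)$ in $\End \frg_2$ is a semisimple algebra containing $\Ad(\eta)$. Its trace form is nondegenerate. Choose a basis $\Ad(\delta_j)$ with $\delta_j \in \Delta$. For $\gamma \in \eta \Delta$, all $\tr \Ad(\gamma \delta_j)$ are integers. Thus $\Ad(\eta \Delta)$, and hence $\Ad(\Gamma_2)$, has bounded denominators, and $\Gamma_2$ preserves a lattice in $\frg_2$. The same argument in $\End \frg'$ shows that $\Gamma_2$ acts on $\frg'$ by a bounded group. By Zariski density, the corresponding factors of $\Gad_2(\R)$ are compact.
\end{proof}


\section{Gauss sums over closed geodesics}\label{s4}

\subsection{Definitions}

In this section, $\Gamma$ is arithmetic. Let $K$ be the closure of $\Lambda$ in $G(\A_f)$. It is compact and open by strong approximation~\cite[Section 7.4]{PlR94}. We put
\[
	\Lambda^c := G(\Q) \cap K, \qquad \Gamma^c := \Gamma \cdot \pi(\Lambda^c).
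\]
The group $\Gamma$ normalizes $\Lambda$, and hence $\Lambda^c$. Thus $\Gamma^c$ is a lattice in $\calG$, possibly with torsion. Any congruence lattice containing $\Gamma$ contains $\pi(\Lambda^c)$, so $\Gamma^c$ is the congruence closure. Since $\Gamma \cap \pi(\Lambda^c) = \pi(\Lambda)$, we have
\begin{equation}\label{index}
	[\Gamma^c : \pi(\Lambda^c)] = [\Gamma : \pi(\Lambda)].
\end{equation}

Choose a basis $e_1, \dots, e_d$ of $\frg$, and let $\omega$ be the invariant $d$-form on $G$ with $\omega(e_1, \dots, e_d) = 1$. For each place $v$ of $\Q$, we consider the Haar measure
\[
	\mu_v := \lvert \det (\kappa(e_i, e_j)) \rvert_v^{1/2} \, \lvert \omega \rvert_v
\]
on $G(\Q_v)$, which does not depend on the basis. By the product formula, $\prod_v \mu_v$ is the Tamagawa measure. For a squarefree integer $N \geq 1$, let $K_N$ be the projection of $K$ to $\prod_{p \mid N} G(\Q_p)$, and put $\mu_N := \prod_{p \mid N} \mu_p$.

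The group $G(\R)$ is the product of a noncompact factor determined by $X$ and some copies of the simply connected compact group of the same type. The number of copies is determined by $X$ and $d$. Hence the image of $\mu_\infty$ under an orbit map $G(\R) \to X$ is the Riemannian measure multiplied by a constant $c(X,d) > 0$.

Let $\Pi \subset P$ be the union of the $W$-orbits of the fundamental weights, and $r := \lvert \Pi \rvert$. The set $\Pi$ generates $P$ and is preserved by all automorphisms of $\Phi$. For $g$ in a maximal torus, we put
\begin{equation}\label{fD}
	f(g) := \sum_{\beta \in \Phi} (\beta(g) - 1), \qquad D_g(x) := \prod_{\lambda \in \Pi} (x - \lambda(g)).
\end{equation}
The function $f$ and the coefficients of $D_g$ extend to regular class functions on $G$ defined over $\Q$. We have $f(g) = \tr \Ad(g) - d$, and $D_g(x) = (x-1)^r$ if and only if $g$ is unipotent. These functions take values in $\Z_p$ on every compact subgroup of $G(\Q_p)$, and hence in $\Z$ on $\Lambda$.

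\begin{defi}\label{def-phi}
	For a squarefree $N \geq 1$ and integers $a, b \geq 1$, we define
	\[
		\varphi_{N,a,b}(\gamma) := \sum_{\substack{g \in G(\Q),\ \pi(g) = \gamma \\ D_g(x) \equiv (x-1)^r \ (\mathrm{mod}\ N^a)}} e^{2\pi i f(g)/N^b} \qquad (\gamma \in \Gamma).
	\]
\end{defi}

This is a class function which vanishes outside $\pi(\Lambda)$ and factors through a finite quotient of $\Gamma$.

\subsection{The volume of the congruence closure}

The condition on $D_g$ serves to remove all critical points of $f$ except the identity.

\begin{lem}\label{critical}
	The identity is a critical point of $f$ with Hessian $\kappa$. For each prime $p$ and all sufficiently large $a$, it is the only critical point of $f$ in
	\[
		U_p(a) := \{ g \in K_p \mid D_g(x) \equiv (x-1)^r \ (\mathrm{mod}\ p^a) \}.
	\]
\end{lem}

\begin{proof}
	The first assertion follows from $f(\exp Y) = \frac{1}{2} \kappa(Y,Y) + \cdots$. Since $\kappa$ is nondegenerate, the identity is an isolated critical point. Hence the other critical points in $K_p$ form a compact set. The sets $U_p(a)$ are compact and decrease to the set of unipotent elements of $K_p$. It is thus enough to show that a unipotent element $u \neq 1$ is not critical.

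	Write $u = \exp Y_+$, and complete $Y_+$ to an $\mathfrak{sl}_2$-triple $(Y_+, Y_0, Y_-)$. The derivative of $f(u \exp(s Y_-))$ at $s = 0$ is
	\[
		\tr(\Ad(u) \ad Y_-) = \sum_{j \geq 0} \frac{1}{j!} \tr \bigl( (\ad Y_+)^j \ad Y_- \bigr).
	\]
	The $j$-th operator shifts the eigenvalues of $\ad Y_0$ by $2j-2$, so only $j = 1$ contributes. The sum equals $\kappa(Y_+, Y_-) = \frac{1}{2} \kappa(Y_0, Y_0)$. This is nonzero, because the eigenvalues of $\ad Y_0$ are integers and not all zero.
\end{proof}

\begin{thm}\label{Gauss}
	Let $N \geq 1$ be squarefree. For all sufficiently large $a$, and all $b$ sufficiently large in terms of $a$, we have
	\[
		N^{bd/2} \, \lvert \langle \varphi_{N,a,b} \rangle_\Gamma \rvert = \frac{\lvert Z(\Q) \rvert}{[\Gamma : \pi(\Lambda)] \, \mu_N(K_N)}.
	\]
\end{thm}

\begin{proof}
	Let $\psi_p$ be the character of $\Q_p/\Z_p$ with $\psi_p(x) = e^{2\pi i x}$ for $x \in \Z[1/p]$, and put $U := K_N \cap \prod_{p \mid N} U_p(a)$. The map $\Lambda \to \pi(\Lambda)$ has kernel $Z(\Q)$, and the image of $\Lambda$ is dense in $K_N$. By Proposition~\ref{Chebotarev}, we have
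	\[
		\langle \varphi_{N,a,b} \rangle_\Gamma = \frac{\lvert Z(\Q) \rvert}{[\Gamma : \pi(\Lambda)] \, \mu_N(K_N)} \int_U \prod_{p \mid N} \psi_p \bigl( N^{-b} f(g_p) \bigr) \, d\mu_N(g).
	\]
	Take $a$ so large that Lemma~\ref{critical} applies to every $p \mid N$. The compact open set $U$ is a finite disjoint union of products $\prod_{p \mid N} B_p$ with $B_p \subset U_p(a)$ compact and open. Exactly one of these products contains the identity. In each of the others, some $B_p$ contains no critical point of $f$. By Lemma~\ref{phase} (1), their contributions vanish for large $b$.

	In exponential coordinates near the identity, $\mu_p$ is $\lvert \det(\kappa(e_i,e_j)) \rvert_p^{1/2} \, dx$. Hence Lemma~\ref{phase} (2) applies to each factor of the remaining product. For large $b$, the integral over this product has absolute value
	\[
		\prod_{p \mid N} \lvert N^{-b} \rvert_p^{-d/2} = N^{-bd/2}. \qedhere
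	\]
\end{proof}

\begin{cor}[Theorem~\ref{intro-volume}]\label{volume-formula}
	As $N$ runs over $2, 2 \cdot 3, 2 \cdot 3 \cdot 5, \dots$, we have
	\[
		\lim_{N} \lim_{a \to \infty} \lim_{b \to \infty} N^{bd/2} \, \lvert \langle \varphi_{N,a,b} \rangle_\Gamma \rvert = c(X,d) \vol(\Gamma^c \backslash X).
	\]
\end{cor}

\begin{proof}
	For large $N$ in this sequence, $K = K_N \times \prod_{p \nmid N} G(\Z_p)$. Hence $\mu_N(K_N)$ tends to $\mu_f(K)$, where $\mu_f := \prod_p \mu_p$. The Tamagawa number of the simply connected group $G$ is $1$ (Kottwitz~\cite{Kot88}), and $G(\A) = G(\Q) (G(\R) \times K)$ by strong approximation. Since the kernel of $\Lambda^c \to \calG$ is $Z(\Q)$, we obtain
	\[
		\frac{1}{\mu_f(K)} = \mu_\infty(\Lambda^c \backslash G(\R)) = \frac{c(X,d)}{\lvert Z(\Q) \rvert} \vol(\pi(\Lambda^c) \backslash X).
	\]
	By \eqref{index}, the last volume equals $[\Gamma : \pi(\Lambda)] \vol(\Gamma^c \backslash X)$. The formula now follows from Theorem~\ref{Gauss}.
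\end{proof}

\begin{ex}
	Let $G$ be the norm one group of an indefinite quaternion division algebra over $\Q$, and suppose that $\Gamma = \pi(\Lambda)$. Then $d = 3$, $f(g) = t^2 - 4$, and $D_g(x) = x^2 - tx + 1$, where $t$ is the reduced trace of $g$. Let $p$ be an odd prime with $K_p = \SL_2(\Z_p)$, and take $(N,a,b) = (p,1,2)$.

	Consider a residue class modulo $p$ on which $t \equiv 2 \pmod p$. If it is not the class of the identity, then $(t-2)/p$ is uniformly distributed modulo $p$ on it, and its contribution is $0$. On the class of the identity, we have $t \equiv 2 \pmod{p^2}$. Therefore
	\[
		\langle \varphi_{p,1,2} \rangle_\Gamma = \frac{2}{\lvert \SL_2(\F_p) \rvert} = \frac{2}{1 - p^{-2}} \cdot p^{-3}.
	\]
	This is the value in Theorem~\ref{Gauss}, since $\lvert Z(\Q) \rvert = 2$ and $\mu_p(K_p) = 1 - p^{-2}$.
\end{ex}

\subsection{Isospectral manifolds}

\begin{thm}[Theorem~\ref{intro-main}]\label{main}
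	Suppose that $\Gamma_1 \backslash X$ and $\Gamma_2 \backslash X$ are isospectral and that $\Gamma_1$ is arithmetic. Then $\Gamma_2$ is arithmetic, and we have
	\[
		\vol(\Gamma_1^c \backslash X) = \vol(\Gamma_2^c \backslash X), \qquad [\Gamma_1^c : \Gamma_1] = [\Gamma_2^c : \Gamma_2].
	\]
	Moreover, for every squarefree $N$, the volume $\mu_N(K_N)$ is the same for both lattices.
\end{thm}

\begin{proof}
	By Proposition~\ref{trace-formula}, the two manifolds have the same volume and the same set of lengths. Hence $\Gamma_2$ is arithmetic by Corollary~\ref{arithmetic}, and $d_1 = d_2$ by Theorem~\ref{tori}.

	Fix $N, a, b$, and let $\varphi_i$ be the function $\varphi_{N,a,b}$ on $\Gamma_i$. Let $\gamma_1 \in \Gamma_1$ and $\gamma_2 \in \Gamma_2$ be generic elements of the same length. The isomorphism $\iota$ of Theorem~\ref{tori} is defined over $\Q$, so it maps the rational lifts of $\gamma_2$ bijectively to those of $\gamma_1$. Since $\iota^*$ is an isomorphism of root systems, it also maps $\Pi_1$ to $\Pi_2$. Thus $\iota$ preserves the functions \eqref{fD}, and
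	\[
		\varphi_1(\gamma_1) = \varphi_2(\gamma_2).
	\]
	By Theorem~\ref{tori} again, the generic elements of $\Gamma_1$ and of $\Gamma_2$ have the same set of lengths. Consequently, there is a bounded function $h$ on $(0, \infty)$ such that $\varphi_i(\gamma) = h(\ell(\gamma))$ for every generic $\gamma \in \Gamma_i$ and $i = 1, 2$. Lemma~\ref{density} and Proposition~\ref{trace-formula} give
	\[
		\langle \varphi_1 \rangle_{\Gamma_1} = \langle h \circ \ell \rangle_{\Gamma_1} = \langle h \circ \ell \rangle_{\Gamma_2} = \langle \varphi_2 \rangle_{\Gamma_2}.
	\]
	By Corollary~\ref{volume-formula}, the congruence closures have the same covolume. Dividing $\vol(\Gamma_i \backslash X)$ by this covolume, we get the equality of the indices. The last assertion follows by comparing Theorem~\ref{Gauss} for $N$ and for $1$.
\end{proof}


\appendix

\section{Stationary phase}\label{sA}

We recall the proof of the following well-known fact. As above, $\psi_p$ is a character of $\Q_p$ with kernel $\Z_p$, and $dx$ gives $\Z_p^d$ volume $1$.

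\begin{lem}\label{phase}
	Let $B$ be a compact $p$-adic analytic manifold of dimension $d$, with a measure $\mu$ which is locally a constant multiple of $dx$. For an analytic function $f: B \to \Q_p$ and $A \in \Q_p$, put $I(A) := \int_B \psi_p(A f) \, d\mu$.
	\begin{enumerate}
		\item If $f$ has no critical point, then $I(A) = 0$ for all large $\lvert A \rvert_p$.
		\item Suppose that $f$ has exactly one critical point, and that in a chart around it the Hessian $Q$ is nondegenerate and $\mu = \lvert \det Q \rvert_p^{1/2} dx$. Then $\lvert I(A) \rvert = \lvert A \rvert_p^{-d/2}$ for all large $\lvert A \rvert_p$.
	\end{enumerate}
\end{lem}

\begin{proof}
	For (1), we divide $B$ into finitely many boxes on which $f$ is the first coordinate and $\mu$ is a multiple of $dx$. For large $\lvert A \rvert_p$, the integral in the first coordinate vanishes.

	For (2), we may assume that the critical value is $0$. By the Morse lemma for convergent power series, after a change of coordinates tangent to the identity we have $f(x) = \frac{1}{2} Q(x,x)$ on a small lattice $L \subset \Q_p^d$. By (1), the complement of $L$ may be discarded. Let $L^*$ be the dual lattice with respect to $Q$. Writing the two variables of integration as $x + y$ and $x$, we get
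	\[
		\lvert I(A) \rvert^2 = \lvert \det Q \rvert_p \int_L \psi_p \left( \frac{A}{2} Q(y,y) \right) \int_L \psi_p(A Q(x,y)) \, dx \, dy.
	\]
	The inner integral is $\vol(L)$ if $y \in A^{-1} L^*$, and $0$ otherwise. For large $\lvert A \rvert_p$, the lattice $A^{-1} L^*$ is contained in $L$, and $\frac{A}{2} Q(y,y) \in \Z_p$ on it. Hence
	\[
		\lvert I(A) \rvert^2 = \lvert \det Q \rvert_p \vol(L) \vol(L^*) \, \lvert A \rvert_p^{-d} = \lvert A \rvert_p^{-d}. \qedhere
	\]
\end{proof}


\end{document}
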